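\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[left=1in,top=1in,right=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title{Power-law decay at criticality on symmetric nilpotent groups and their sandwiches}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study bond percolation on a Cayley graph of a nilpotent group whose symmetries leave no line of the Lie algebra invariant. We prove that the volume of the critical cluster has a power-law tail and that the percolation probability is H\"older continuous. Groups of every nilpotency class occur. The tail bound persists, with the same constants, for the projection of the cluster in the product of such a group with any transitive graph. The case of an invariant line, which includes the three-dimensional Heisenberg group, is left open.
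\end{abstract}

\section{Introduction}

Damron, Newman and Sidoravicius \cite{DNS} showed that critical site percolation on the sandwich $\ZZ^2\times\{0,1\}$ has no infinite cluster, and asked about other sandwiches. For bond percolation that question, and the one about $\ZZ^d$ which prompted it, have since been answered. Slabs were treated in \cite{DST}. The lattice $\ZZ^d$ was treated through the reduction of Kozma and Nitzan \cite{KN} in \cite{Leder}, and by another method in \cite{WY}. All quasi-transitive graphs with $p_c<1$ are covered by \cite{OAI}.

The next question is whether the critical cluster obeys a power law. Such a bound is known for planar lattices and slabs \cite{NTW}, in high dimensions \cite{HS,FH}, and for unimodular transitive graphs of exponential growth \cite{Hut}. Very recently Feng \cite{Feng} proved it for the nearest-neighbor lattice $\ZZ^d$ in every dimension; he reports an independent preprint of Demin \cite{Demin}. The transitive graphs of polynomial growth are, up to quasi-isometry, the Cayley graphs of nilpotent groups. Their supercritical phase is well understood \cite{CMT}, but we know of no critical power law for a nilpotent group that is not virtually abelian. We prove one for a class of such groups.

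The proof in \cite{Feng} steers a cluster through a grid of boxes, using the symmetries of the cube. In a nilpotent group the coordinates deep in the central series are not additive, and there is no such grid. Our main observation is that it suffices to steer \emph{two} coordinates, with the help of one rotation, and to do so only while the cluster stays in a region where those two coordinates are nearly additive. Leaving the region is counted as a success. The resulting estimate has absolute constants, so it can be applied to the layers of the group one after another.

\subsection{Main results and notation}

Let $\Gamma$ be an infinite, finitely generated, torsion-free nilpotent group, let $S$ be a finite symmetric generating set, and let $\Sigma$ be a finite group of automorphisms of $\Gamma$ that preserve $S$. Then $\Sigma$ acts linearly on the Lie algebra $\nn$ of the real Malcev completion of $\Gamma$. (For $\Gamma=\ZZ^d$ we have $\nn=\RR^d$.) Let $H$ be any locally finite transitive graph, possibly a single vertex. The \emph{sandwich} $\Gamma\times H$ is the Cartesian product of the Cayley graph of $(\Gamma,S)$ with $H$, and $\pr$ is its projection onto $\Gamma$. Under $\PP_p$ the edges are open independently with probability $p$. We write $\cC$ for the open cluster of a vertex $o$ with $\pr(o)=1$, and $\theta(p)=\PP_p(|\cC|=\infty)$.

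\begin{thm}\label{thm:main}
Suppose that no line of $\nn$ is invariant under $\Sigma$. There are $C,\beta>0$, depending only on $(\Gamma,S,\Sigma)$, such that for every $H$, every $p\in[0,1]$ and every $n\ge1$,
\begin{equation}\label{eq:main}
\PP_p\bigl(|\cC|<\infty,\ |\pr(\cC)|\ge n\bigr)\le Cn^{-\beta}\ .
\end{equation}
\end{thm}

\begin{cor}\label{cor:main}
Under the same hypothesis, $\PP_{p_c}(|\pr(\cC)|\ge n)\le Cn^{-\beta}$. If $H$ is finite, and in particular on the Cayley graph of $\Gamma$ itself, then
\[
\PP_{p_c}(|\cC|\ge n)\le C'n^{-\beta}\quad\text{and}\quad |\theta(p)-\theta(q)|\le C'|p-q|^{\beta/(1+\beta)}
\]
for some $C'$ and all $n\geq 1$ and $p,q\in[0,1]$.
\end{cor}

\begin{proof}
For $p<p_c$ the cluster is finite almost surely. The event $\{|\pr(\cC)|\ge n\}$ is an increasing union of events that depend on finitely many edges, so its probability is lower semicontinuous in $p$. Letting $p\uparrow p_c$ in \eqref{eq:main} gives the first claim, and the volume bound follows from $|\cC|\le|H|\,|\pr(\cC)|$. Let $\Delta$ be the degree. The event $\{|\cC|\ge n\}$ can be decided by examining at most $\Delta n$ edges, so its probability is $\Delta n$-Lipschitz in $p$. By \eqref{eq:main} this probability is within $C(n/|H|)^{-\beta}$ of $\theta(p)$. Now optimize over $n$.
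\end{proof}

The hypothesis holds in the following examples.
\begin{enumerate}
\item The group of upper unitriangular $k\times k$ matrices over $\ZZ[i]$, $k\ge2$, generated by $I+\zeta E_{j,j+1}$ with $\zeta^4=1$. It has class $k-1$. Here $\Sigma$ consists of the conjugations by diagonal matrices of fourth roots of unity. Every character of $\Sigma$ occurring in $\nn\otimes\mathbb{C}$ takes the value $i$.
\item The free nilpotent group of class two and rank $k\ge3$, with its standard generators and their signed permutations. Here $\nn=\RR^k\oplus\Lambda^2\RR^k$ and both summands are irreducible.
\item The product of two copies of the Heisenberg group, with the standard generators. Here $\Sigma$ is generated by the signed permutations in each factor and the exchange of the factors.
\item $\ZZ^d$ with any generating set preserved by a finite linear group with no invariant line. No reflection is required.
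\end{enumerate}

We do not reach all transitive graphs of polynomial growth. When there is an invariant line, as for the center of the Heisenberg group, our method does not bound the extent of the cluster along that line. It does not bound the extent of the cluster in an infinite $H$ either. We treat only bond percolation, and our exponents are extremely small.

Theorem~\ref{thm:main} comes from a statement about general graphs. Let $G=(V,E)$ be locally finite, and let each edge $e$ be open independently with its own probability $p_e$. A \emph{symmetry} is an automorphism of $G$ that preserves these probabilities. Fix $o\in U\subset V$. A map $\varphi:V\to\RR^2$ with $\varphi(o)=0$ is a \emph{rotating chart on $U$} if there is a rotation $R$ of the plane, of finite order at least three, such that the following hold.
\begin{enumerate}
\item[(R1)] $|\varphi(v)-\varphi(v')|\le1$ whenever $v,v'\in U$ are neighbors.
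\item[(R2)] For every $z\in U$ and $j\in\ZZ$ there is a symmetry $g$ with $g(o)=z$ and
\[
|\varphi(g(v))-\varphi(z)-R^j\varphi(v)|\le1\quad\text{for all }v\in U\ .
\]
\end{enumerate}

\begin{thm}\label{thm:chart}
There are absolute constants $C_0,\alpha>0$ such that for every rotating chart $\varphi$ on $U$ and every $n\ge1$,
\begin{equation}\label{eq:chart}
\PP\Bigl(|\cC|<\infty,\ \cC\subset U,\ \max_{v\in\cC}|\varphi(v)|\ge n\Bigr)\le C_0n^{-\alpha}\ .
\end{equation}
\end{thm}

Nothing is assumed here about degrees, growth or the fibers of $\varphi$. With $U=V$ the theorem bounds the horizontal extent of finite clusters in $\ZZ^2\times H$ for every transitive $H$, and also in the Heisenberg group with its standard generators.

We use Harris' inequality and one further input, the path comparison inequality of Feng \cite[Theorem~2]{Feng}, which is recalled in the appendix. The use of a scale at which the one-arm probability is almost constant, together with a second moment estimate along a fixed path, is also due to Feng, and Section~\ref{sec:flat} adapts this to charts. In place of the exploration argument of \cite{KN} on which he relies, we use a multiscale argument with disjoint corridors.

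In Section~\ref{sec:corridors} we show that \eqref{eq:chart} holds once all paths at one scale are very likely to be connected onward in every direction. In Section~\ref{sec:flat} we find such a scale whenever the one-arm probability decays slowly, and this proves Theorem~\ref{thm:chart}. Section~\ref{sec:layers} deduces Theorem~\ref{thm:main}.

\section{Connections from paths imply that finite clusters are small}\label{sec:corridors}

Fix a rotating chart $\varphi$ on $U$. For $x\in\RR^2$, a unit vector $u$ and $t>0$, put
\[
D(x,t)=\{v\in V:|\varphi(v)-x|\le t\}\ ,\qquad \Pi(x,u,t)=\{v\in V:\langle\varphi(v)-x,u\rangle\ge t\}\ .
\]
For a finite set $X\subset W\subset V$, the \emph{cluster of $X$ in $W$} is the set of vertices joined to $X$ by an open path in $W$. We write
\[
X\leadsto T\text{ in }W
\]
if this cluster is infinite, or meets $T$, or meets $V\setminus U$. This event is increasing in $X$, $T$ and $W$, and it depends only on edges with both endpoints in $W$.

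The following lemma is derived from Feng's inequality in the appendix.

\begin{lem}\label{lem:compare}
Let $X_0\subset W$ be finite, nonempty and connected, and let $Q,T\subset V$. Suppose that $\PP(X\leadsto T\text{ in }W)\ge1-\delta$ for every finite connected $X$ with $X_0\subset X\subset W$ that meets $Q$. Then
\[
\PP(X_0\leadsto Q\text{ in }W,\ X_0\not\leadsto T\text{ in }W)\le\delta^{1/3}\ .
\]
\end{lem}

Here ``connected'' refers to the graph $G$, and the edges of $X$ need not be open. A set $X$ that meets $T$ or $V\setminus U$ satisfies the hypothesis trivially.

Let $r\ge1$. An \emph{$r$-path from $x$} is a path in $U$ whose first vertex has image $x$ under $\varphi$, and whose last vertex is the first one with image at distance at least $r$ from $x$. By (R1) it lies in $D(x,r+1)$. We say that $\cP(r,\delta)$ holds if for every $x$, every $r$-path $\gamma$ from $x$ and every unit vector $u$,
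\[
\PP\bigl(\gamma\leadsto\Pi(x,u,10r)\text{ in }D(x,40r)\bigr)\ge1-\delta\ .
\]
Set $K=10^4$ and $\delta_0=10^{-110}$.

\begin{lem}\label{lem:step}
If $\delta\le\delta_0$, then $\cP(r,\delta)$ implies $\cP(Kr,\delta^2)$.
\end{lem}

\begin{proof}
Let $\gamma$ be a $Kr$-path from $x$ and let $u$ be a unit vector. We build seven disjoint corridors that start on $\gamma$ and end in $\Pi(x,u,10Kr)$, and show that each is likely to be crossed.

The two unit vectors at angle $\pi/4$ from $u$ form an orthonormal basis. Along one of them, say $u''$, the images of the endpoints of $\gamma$ differ by at least $Kr/\sqrt2>7000r$. Call the other one $u'$. By (R1) there are vertices $z_1,\dots,z_7$ of $\gamma$ whose images $y_1,\dots,y_7$ have $u''$-coordinates differing pairwise by at least $999r$. One of the endpoints of $\gamma$ has image at distance at least $Kr/2$ from $y_i$, so $\gamma$ contains a $2r$-path $\gamma_i$ from $y_i$.

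Let $k=17K$. For each $i$ and for $t=0,\dots,k$, put
\[
c_t=y_i+tru'\ ,\qquad Q_t=D(c_t,200r)\ ,\qquad W_i=\bigcup_{t=0}^kD(c_t,250r)\ .
\]
The sets $W_1,\dots,W_7$ are pairwise disjoint. Since $|y_i-x|\le Kr+1$, they are contained in $D(x,40Kr)$. Also $\gamma_i\subset Q_0$, and $Q_k\subset\Pi(x,u,10Kr)$ because $17Kr/\sqrt2-(Kr+1)-200r\ge10Kr$.

We claim that for $0\le t<k$,
\begin{equation}\label{eq:onestep}
\PP(\gamma_i\leadsto Q_t\text{ in }W_i,\ \gamma_i\not\leadsto Q_{t+1}\text{ in }W_i)\le\delta^{1/3}\ .
\end{equation}
To apply Lemma~\ref{lem:compare}, let $X\subset W_i$ be a finite connected set that contains $\gamma_i$ and a vertex $v\in Q_t$. We may assume that $X\subset U$ and $v\notin Q_{t+1}$. With $x'=\varphi(v)$ we then have
\[
200r<|c_{t+1}-x'|\le201r\ .
\]
One of the endpoints of $\gamma_i$ has image at distance at least $r$ from $x'$, so $X$ contains an $r$-path from $x'$. Let $e$ be the unit vector pointing from $x'$ to $c_{t+1}$. If $|y-x'|\le40r$ and $\langle y-x',e\rangle\ge10r$, then
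\[
|y-c_{t+1}|^2\le(201r)^2-2\cdot200r\cdot10r+(40r)^2<(200r)^2\ .
\]
Thus $\Pi(x',e,10r)\cap D(x',40r)\subset Q_{t+1}$. Moreover $D(x',40r)\subset W_i$. So $\cP(r,\delta)$ gives $\PP(X\leadsto Q_{t+1}\text{ in }W_i)\ge1-\delta$, and \eqref{eq:onestep} follows.

Summing \eqref{eq:onestep} over $t$, we see that $\gamma_i\leadsto Q_k$ in $W_i$ except with probability $k\delta^{1/3}$. These seven events are independent, and each implies that $\gamma\leadsto\Pi(x,u,10Kr)$ in $D(x,40Kr)$. The latter event therefore fails with probability at most $(k\delta^{1/3})^7$. This is at most $\delta^2$, since $k^{21}<10^{110}$.
\end{proof}

\begin{prop}\label{prop:criterion}
If $\cP(r,\delta_0)$ holds, then for every $n\ge r$ the probability in \eqref{eq:chart} is at most $r/n$.
\end{prop}

\begin{proof}
Put $r_j=K^jr$ and $\delta_j=\delta_0^{2^j}$. By Lemma~\ref{lem:step}, $\cP(r_j,\delta_j)$ holds for every $j\ge0$. Let $t\ge r_j$. We apply Lemma~\ref{lem:compare} with
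\[
X_0=\{o\}\ ,\quad W=V\ ,\quad Q=\{|\varphi|\ge t\}\ ,\quad T=\{|\varphi|\ge t+10r_j\}\ .
\]
If a connected set $X\subset U$ contains $o$ and a vertex $v\in Q$, then it contains an $r_j$-path from $x=\varphi(v)$. Since $\Pi(x,x/|x|,10r_j)\subset T$, the hypothesis of the lemma holds with $\delta=\delta_j$. Hence
\[
\PP\Bigl(|\cC|<\infty,\ \cC\subset U,\ t\le\max_{\cC}|\varphi|<t+10r_j\Bigr)\le\delta_j^{1/3}\le10^{-36(j+1)}\ .
\]
The interval $[r_j,r_{j+1})$ is covered by $10^3$ such intervals. If $r_j\le n<r_{j+1}$, the probability in \eqref{eq:chart} is therefore at most
\[
\sum_{i\ge j}10^3\cdot10^{-36(i+1)}\le K^{-(j+1)}\le r/n\ .\qedhere
\]
\end{proof}

\section{Connection bounds at a flat scale}\label{sec:flat}

For $t>0$ let $A_t$ be the event that an open path in $U$ joins $o$ to a vertex with $|\varphi|\ge t$, and put $\pi(t)=\PP(A_t)$. Let $\mathcal{E}_t$ be the set of edges with both endpoints in $U$ and at least one endpoint in $\{|\varphi|<t\}$. The event $A_t$ is measurable with respect to the $\sigma$-field $\cF_t$ generated by these edges. By (R1) their endpoints satisfy $|\varphi|<t+1$. We will repeatedly use the following consequence: if $g$ is as in (R2), then
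\begin{equation}\label{eq:local}
\text{every endpoint $v$ of an edge of $g(\mathcal{E}_t)$ satisfies }|\varphi(v)-\varphi(z)|<t+2\ .
\end{equation}

We fix the remaining constants, all of which are absolute. Choose an integer $M$ with $e^{-M/4700}\le\delta_0/2$, and put
\[
\kappa=\frac{\delta_0}{4M}\ ,\qquad\eta=\frac{\kappa^5}{2}\ ,\qquad\ell=\lceil\log_2(150M)\rceil\ ,\qquad\alpha_0=\frac1{2(4+\ell/\eta)}\ .
\]
Call $s\ge128$ a \emph{flat scale} if
\begin{gather}
\pi(150Ms)\ge(1-\eta)\pi(s)\ ,\label{eq:flat1}\\
\pi(s)\ge s^{-1/4}\ ,\qquad\text{and}\qquad\pi(t)\le2(s/t)^{1/4}\pi(s)\ \text{ for }2\le t\le s\ .\label{eq:flat2}
\end{gather}

\begin{lem}\label{lem:flat}
If $I>12+2\ell$ is an integer and $\pi(2^I)\ge2^{-\alpha_0I}$, then there is a flat scale $s\le2^{I-\ell}$.
\end{lem}

\begin{proof}
Put $f(0)=0$ and $f(i)=-\log_2\pi(2^i)$ for $1\le i\le I$. Then $f$ is nondecreasing and $f(I)\le\alpha_0I$. Call $i\ge1$ a record if $i/4-f(i)\ge i'/4-f(i')$ for all $0\le i'\le i$. The running maximum of $i/4-f(i)$ increases only at records, and by at most $1/4$ each time. So there are at least $I-4f(I)$ records in $[1,I]$.

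The sum of $f(i+\ell)-f(i)$ over $0\le i\le I-\ell$ is at most $\ell f(I)$, so at most $\ell f(I)/\eta$ of its terms exceed $\eta$. Since
\[
I-(4+\ell/\eta)f(I)\ge I/2>6+\ell\ ,
\]
there is a record $i\in[7,I-\ell]$ with $f(i+\ell)-f(i)\le\eta$. Take $s=2^i$. Then \eqref{eq:flat1} holds because $2^{-\eta}\ge1-\eta$. The record property with $i'=0$ and with $i'=\lfloor\log_2t\rfloor$ gives \eqref{eq:flat2}.
\end{proof}

\begin{prop}\label{prop:sure}
If $s$ is a flat scale, then $\cP(5Ms,\delta_0)$ holds.
\end{prop}

\begin{proof}
Put $r=5Ms$ and $\rho=\pi(s)$, and fix a unit vector $u$. The proof has two steps. We first find an event at scale $s$, of probability comparable to $\rho$, which makes a connection in the direction $u$ at scale $r$ almost certain. We then show that a copy of this event is very likely to occur somewhere along any given $r$-path.

\emph{Step 1.} Let $m\ge3$ be the order of $R$. Consider the rotations by the multiples of $2\pi\lfloor m/3\rfloor/m$ that lie in $[0,2\pi)$. They are powers $R^j$, $j\in J$, with $|J|\le5$, and their consecutive angles differ by at most $2\pi/3$. So for every $y\in\RR^2$ there is $j\in J$ with $\langle R^jy,u\rangle\ge|y|/2$.

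Let $E_j$ be the event that an open path with edges in $\mathcal{E}_{30r}$ joins $o$ to a vertex $v$ with $\langle R^j\varphi(v),u\rangle\ge15r$. Each $E_j$ is increasing and is contained in $A_s$, and $A_{30r}\subset\bigcup_{j\in J}E_j$. Given $\cF_s$, the edges outside $\mathcal{E}_s$ still have a product law. Harris' inequality therefore gives
\[
\prod_{j\in J}\PP(E_j^c\mid\cF_s)\le\PP(A_{30r}^c\mid\cF_s)\ .
\]
By \eqref{eq:flat1}, the integral of the right side over $A_s$ is $\pi(s)-\pi(30r)\le\eta\rho$. By Markov's inequality, the right side is at most $\kappa^5$ on a part of $A_s$ of probability at least $\rho/2$. On that part, one of the factors on the left is at most $\kappa$. Hence there is $j\in J$, fixed from now on, such that the $\cF_s$-measurable event
\[
B=A_s\cap\{\PP(E_j^c\mid\cF_s)\le\kappa\}
\]
satisfies
\begin{equation}\label{eq:B}
\PP(B)\ge\rho/10\ ,\qquad\PP(B\setminus E_j)\le\kappa\rho\ .
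\end{equation}

\emph{Step 2.} Let $\gamma$ be an $r$-path from $x$, and put $N=\lceil1/\rho\rceil$. Then $1\le N\rho\le2$. By \eqref{eq:flat2} we also have $s/N\ge s^{3/4}/2\ge16$. For $1\le i\le M$ and $1\le a\le N$, let $z_{i,a}$ be the first vertex of $\gamma$ with
\[
|\varphi(z_{i,a})-x|\ge4is+as/N\ .
\]
It exists because the right side is at most $r$. By (R1), the left side exceeds the right side by less than one. Let $g_{i,a}$ be a symmetry given by (R2) for $z_{i,a}$ and $j$, and let $B_{i,a}$ and $E_{i,a}$ be the images of $B$ and $E_j$ under it.

On $E_{i,a}$ there is an open path starting at $z_{i,a}$. By \eqref{eq:local} it stays in $D(x,31r+3)\subset D(x,40r)$. By (R2) its last vertex $v$ satisfies
\[
\langle\varphi(v)-x,u\rangle\ge15r-1-(r+1)\ge10r\ .
\]
It is therefore enough to show that some $E_{i,a}$ occurs with probability at least $1-\delta_0$.

Let $Y_i$ be the number of $a$ for which $B_{i,a}$ occurs, so that $\EE Y_i\ge N\rho/10$. For $a\ne b$ put $t=|a-b|s/(8N)$, which lies in $[2,s]$. The images of $z_{i,a}$ and $z_{i,b}$ are at distance at least $|a-b|s/N-1\ge4t$. Since $B\subset A_t$ and $t+2\le2t$, it follows from \eqref{eq:local} that $B_{i,a}$ and $B_{i,b}$ are contained in two independent copies of $A_t$. So by \eqref{eq:flat2},
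\[
\PP(B_{i,a}\cap B_{i,b})\le\pi(t)^2\le4\Bigl(\frac{8N}{|a-b|}\Bigr)^{1/2}\rho^2\ .
\]
Summing over $a$ and $b$ gives
\[
\EE Y_i^2\le N\rho+16\sqrt8\,(N\rho)^2\le47(N\rho)^2\ ,
\]
and the Cauchy--Schwarz inequality yields $\PP(Y_i>0)\ge1/4700$.

If $i\ne i'$, the images of $z_{i,a}$ and $z_{i',b}$ are at distance at least $3s-1\ge2(s+2)$. Thus $Y_1,\dots,Y_M$ are independent, again by \eqref{eq:local}. Using \eqref{eq:B}, we conclude that
\begin{align*}
\PP(\text{no }E_{i,a}\text{ occurs})&\le\PP(Y_1=\dots=Y_M=0)+\sum_{i,a}\PP(B_{i,a}\setminus E_{i,a})\\
&\le e^{-M/4700}+2M\kappa\le\delta_0\ .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chart}]
Let $I=\lfloor\log_2\sqrt n\rfloor$. By increasing $C_0$ we may assume that $I>12+2\ell$. The event in \eqref{eq:chart} is contained in $A_{2^I}$. So if $\pi(2^I)<2^{-\alpha_0I}$, its probability is at most $2n^{-\alpha_0/2}$. Otherwise Lemma~\ref{lem:flat} and Proposition~\ref{prop:sure} show that $\cP(r,\delta_0)$ holds for some $r\le5M2^{I-\ell}\le\sqrt n$. Proposition~\ref{prop:criterion} then bounds the probability by $n^{-1/2}$. The theorem follows with $\alpha=\alpha_0/2$.
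\end{proof}

\section{Charts on the layers of a nilpotent group}\label{sec:layers}

We return to the setting of Theorem~\ref{thm:main}. Let
\[
\nn=\nn_1\supset\dots\supset\nn_c\supset\nn_{c+1}=0
\]
be the lower central series. Since $\Sigma$ is finite, $\nn$ has a $\Sigma$-invariant inner product. Let $V_k$ be the orthogonal complement of $\nn_{k+1}$ in $\nn_k$. It is $\Sigma$-invariant. For $x\in\Gamma$ write $\log x=x_1+\dots+x_c$ with $x_k\in V_k$. Then $(\sigma x)_k=\sigma x_k$ for every $\sigma\in\Sigma$.

We need two standard facts. First, $\log\Gamma$ is contained in a lattice of the vector space $\nn$; see \cite[Chapter~5]{CG}. Second, the Baker--Campbell--Hausdorff formula gives
\begin{equation}\label{eq:bch}
(xy)_k=x_k+y_k+P_k(x_1,\dots,x_{k-1},y_1,\dots,y_{k-1})\ ,
\end{equation}
where $P_k$ is a polynomial map of degree at most $c$. Components of index $k$ or more do not enter $P_k$, because any bracket involving one of them lies in $\nn_{k+1}$.

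Call a plane in $V_k$ \emph{rotating} if some $\sigma\in\Sigma$ preserves it and acts on it as a rotation of order at least three.

\begin{lem}\label{lem:planes}
If no line of $\nn$ is invariant under $\Sigma$, then each $V_k$ is spanned by rotating planes.
\end{lem}

\begin{proof}
The span of the rotating planes is $\Sigma$-invariant, and so is its orthogonal complement $Z$ in $V_k$. No element of $\Sigma$ has a non-real eigenvalue on $Z$, since such an eigenvalue would give a rotating plane in $Z$. Hence every element acts on $Z$ as the identity or as an involution. A group of such maps is commutative and can be diagonalized simultaneously. If $Z\ne0$, this gives an invariant line.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each $k$ choose finitely many rotating planes that span $V_k$, and let $\Psi_k$ be the set of orthogonal projections onto them. We identify each plane isometrically with $\RR^2$. If $\sigma$ acts as the rotation $R$ on the plane of $\psi\in\Psi_k$, then $\psi\sigma=R\psi$, because $\sigma$ is orthogonal. There is $b\ge1$, depending only on $(\Gamma,S,\Sigma)$, such that for all $k$ and all $w\ge1$:
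\begin{enumerate}
\item[(a)] $|\xi|\le b\max_{\psi\in\Psi_k}|\psi(\xi)|$ for all $\xi\in V_k$;
\item[(b)] $|(xy)_k-x_k-y_k|\le bw^c$ whenever $|x_i|,|y_i|\le w$ for all $i<k$;
\item[(c)] $|(xs)_k-x_k|\le bw^c$ whenever $s\in S$ and $|x_i|\le w$ for all $i<k$.
\end{enumerate}
Here (b) and (c) follow from \eqref{eq:bch}.

Given $w\ge1$, put $w_1=w$ and $w_{k+1}=b^2w_k^{c+1}$. For $1\le k\le c+1$ define
\[
U_k=\{(x,h)\in\Gamma\times H:\ |x_i|\le w_k\text{ for all }i<k\}\ .
\]
Thus $U_1$ is the whole vertex set. Fix $k\le c$ and $\psi\in\Psi_k$, with associated $\sigma$ and $R$. We claim that
\[
\varphi(x,h)=\frac{\psi(x_k)}{bw_k^c}
\]
is a rotating chart on $U_k$. Condition (R1) follows from (c), since edges of $H$ do not change $\varphi$. For (R2), write $o=(1,h_0)$ and let $(z,h_1)\in U_k$. Choose an automorphism $\tau$ of $H$ with $\tau(h_0)=h_1$, and put
\[
g(x,h)=(z\,\sigma^j(x),\tau(h))\ .
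\]
This is a symmetry of the sandwich, and it maps $o$ to $(z,h_1)$. If $(x,h)\in U_k$, then the first $k-1$ components of both $z$ and $\sigma^j(x)$ have norm at most $w_k$. So (b) and the identity $\psi\sigma^j=R^j\psi$ give (R2).

Suppose now that $\cC$ is finite and $\cC\not\subset U_{c+1}$. Then there is $k\le c$ with $\cC\subset U_k$ and $\cC\not\subset U_{k+1}$. Since $w_{k+1}\ge w_k$, some $(x,h)\in\cC$ has $|x_k|>w_{k+1}$. By (a), one of the charts just constructed on $U_k$ satisfies $|\varphi(x,h)|\ge w_k\ge w$. Applying Theorem~\ref{thm:chart} to each chart, we obtain
\[
\PP_p(|\cC|<\infty,\ \cC\not\subset U_{c+1})\le C_0\,w^{-\alpha}\sum_{k=1}^c|\Psi_k|\ .
\]
Finally, $w_{c+1}$ is a constant times a fixed power of $w$, and $\log\Gamma$ lies in a lattice. Hence $|\pr(U_{c+1})|\le b'w^{a}$, with $a$ and $b'$ depending only on $(\Gamma,S,\Sigma)$. For $n\ge2b'$ we take $w=(n/2b')^{1/a}$. This gives \eqref{eq:main} with $\beta=\alpha/a$, and smaller $n$ are absorbed into $C$.
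\end{proof}

The proof does not use that all edges have the same parameter. The bound \eqref{eq:main} holds, with the same constants, for any edge probabilities that are invariant under $\Gamma$, $\Sigma$ and a transitive group of automorphisms of $H$.

\appendix
\section{Path comparison in an infinite graph}

We recall the inequality on which Lemma~\ref{lem:compare} rests.

\begin{thm}[{Feng \cite[Theorem~2]{Feng}}]\label{thm:feng}
Consider independent bond percolation on a finite graph, with parallel edges and arbitrary edge probabilities in $[0,1]$ allowed. Let $o$ be a vertex, let $Q$ be a set of vertices with $o\notin Q$ and $\PP(o\leftrightarrow Q)>0$, and let $T$ be any set of vertices. Then
\[
\PP(o\not\leftrightarrow T\mid o\leftrightarrow Q)\le\Bigl(\max_\gamma\PP(\gamma\not\leftrightarrow T)\Bigr)^{1/3}\ .
\]
The maximum is over the self-avoiding paths from $o$ that end at their first visit to $Q$. Such a path need not be open, and $\gamma\not\leftrightarrow T$ means that no vertex of $\gamma$ is joined to $T$ by an open path.
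\end{thm}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
If $X_0$ meets $Q$, the hypothesis applies to $X=X_0$ and there is nothing to prove. So assume that it does not. Put $T'=T\cup(V\setminus U)$. The event in the lemma says that the cluster of $X_0$ in $W$ is finite, avoids $T'$ and meets $Q$.

Take finite sets $W_k\supset X_0$ increasing to $W$. Let $G_k$ be the finite graph induced by $W_k$ and its neighbors in $W$, and let $T_k$ be the set of vertices of $G_k$ that lie in $T'$ or outside $W_k$. For a set $X$ of vertices of $G_k$, the event that $X\not\leftrightarrow T_k$ in $G_k$ is exactly the event that the cluster of $X$ in $W$ is contained in $W_k\setminus T'$. In particular it implies that $X\not\leadsto T$ in $W$.

Contract $X_0$ to a single vertex of $G_k$. The vertices of a path from this vertex to $Q\cap W_k$ form, together with $X_0$, a finite connected set $X\subset W$ that meets $Q$. By hypothesis, $\PP(X\not\leftrightarrow T_k\text{ in }G_k)\le\delta$. Theorem~\ref{thm:feng} now gives
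\[
\PP(\text{the cluster of $X_0$ in $W$ is contained in $W_k\setminus T'$ and meets }Q)\le\delta^{1/3}\ .
\]
(If $X_0$ cannot reach $Q\cap W_k$ in $G_k$, the left side is zero.) As $k\to\infty$, these events increase to the event in the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CMT} D. Contreras, S. Martineau and V. Tassion. Supercritical percolation on graphs of polynomial growth. \emph{Duke Math. J.} \textbf{173} (2024).

\bibitem{CG} L. Corwin and F. P. Greenleaf. \emph{Representations of Nilpotent Lie Groups and Their Applications, Part I}. Cambridge University Press, 1990.

\bibitem{DNS} M. Damron, C. M. Newman and V. Sidoravicius. Absence of site percolation at criticality in $\ZZ^2\times\{0,1\}$. \emph{Random Structures Algorithms} \textbf{47} (2015).

\bibitem{Demin} Demin. Preprint, Zenodo, 13 December 2026, as reported in \cite{Feng}.

\bibitem{DST} H. Duminil-Copin, V. Sidoravicius and V. Tassion. Absence of infinite cluster for critical Bernoulli percolation on slabs. \emph{Comm. Pure Appl. Math.} \textbf{69} (2016), 1397--1411.

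\bibitem{Feng} Y. Feng. Polynomial decay of the one-arm probability for critical percolation in dimensions three and higher. arXiv:2612.24674 (2026).

\bibitem{FH} R. Fitzner and R. van der Hofstad. Mean-field behavior for nearest-neighbor percolation in $d>10$. \emph{Electron. J. Probab.} \textbf{22} (2017), no. 43.

\bibitem{HS} T. Hara and G. Slade. Mean-field critical behaviour for percolation in high dimensions. \emph{Comm. Math. Phys.} \textbf{128} (1990), 333--391.

\bibitem{Hut} T. Hutchcroft. Locality of the critical probability for transitive graphs of exponential growth. \emph{Ann. Probab.} \textbf{48} (2020), 1352--1371.

\bibitem{KN} G. Kozma and S. Nitzan. A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. arXiv:2401.12397 (2024).

\bibitem{Leder} J. Leder. $\theta(p_c)=0$ for Bernoulli bond percolation on $\ZZ^d$ in all dimensions $d\ge2$. Lean 4 formalization produced by Anthropic's Claude (2026).

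\bibitem{NTW} C. M. Newman, V. Tassion and W. Wu. Critical percolation and the minimal spanning tree in slabs. \emph{Comm. Pure Appl. Math.} \textbf{70} (2017).

\bibitem{OAI} OpenAI. No percolation at criticality on quasi-transitive graphs. Preprint, \texttt{github.com/openai/math} (2026).

\bibitem{WY} W. Wu and S. Yang. A new proof for $\theta(p_c)=0$. arXiv:2612.32129 (2026).

\end{thebibliography}

\end{document}
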